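\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ba}{\mathbb{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\newcommand{\x}{\mathfrak{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\argmin}{arg\,min}

\title[The sharp convergence rate of multiphase thresholding]{From non-local perimeters to triple junctions: The sharp convergence rate of multiphase thresholding}
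\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of accuracy of the Merriman--Bence--Osher thresholding scheme for planar networks with triple junctions. For any number of phases and any admissible surface tensions, the phases and the energy computed with time step $h$ are within $O(\sqrt h)$ of those of a smooth network moving by curvature. A three-phase example with equal surface tensions shows that the error in the phases can be of exactly this order. The proof compares non-local perimeters at different length scales to obtain a sharp stability inequality, and then applies a duality argument on the moving network. The order $\sqrt h$ had been predicted by formal expansions and computations, but to our knowledge no rate had been proved in the presence of a junction.
\end{abstract}

\maketitle

\noindent\textbf{\textit{Keywords and phrases.}} threshold dynamics, rates of convergence, multiphase mean curvature flow, triple junctions, non-local perimeters

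\noindent\textbf{\textit{Mathematics Subject Classification.}} 65M15, 53E10, 49Q20, 35K51

\section{Introduction}

The subject of this paper is the accuracy of threshold dynamics when three or more phases meet. For two phases the error of the method has been understood for twenty years. With triple junctions, the published convergence theorems come without rates. Here we combine new estimates for non-local perimeters with the stability of the limiting flow and obtain matching upper and lower bounds for the error in the plane.

The scheme of Merriman, Bence and Osher \cite{MBO} evolves a partition by repeating two operations. The indicator function of each phase is diffused for a time $h$, and each point is then assigned to the phase whose diffused indicator is largest. Junctions need no special treatment, which has made the scheme a standard tool for simulating grain growth. On graphs it is used for data clustering; see \cite{LL2} and its references. Esedo\u{g}lu and Otto \cite{EO} extended it to unequal surface tensions and found that each step is a minimizing movement for a non-local perimeter.

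For two phases, convergence to mean curvature flow was proved in \cite{Evans,BG}, and Ishii \cite{Ishii} showed that the optimal rate for smooth flows is $h$. These works use the comparison principle, which fails for three phases. In the multiphase case, Laux and Otto \cite{LO,LO2} proved convergence to weak solutions under the hypothesis that the energies converge; see also \cite{LL1}. Their arguments rest on compactness and give no error bound. On the other hand, formal and numerical work going back to Ruuth \cite{Ruuth} indicates that junctions lower the order of the method from $h$ to $\sqrt h$. We prove that $\sqrt h$ is the true order.

Our starting point is the strategy used by Garc\'ia Trillos, Murray and Thorpe \cite{GMT} to obtain rates for Cheeger cuts of data clouds. They mollify a discrete cut, use subadditivity to compare its non-local perimeters at different scales, and then let a continuum stability inequality turn the energy estimate into an estimate for the sets. Two difficulties arise when this strategy is applied to moving partitions. First, a mollified partition contains mixtures of three phases, which cannot be rounded off without a loss of energy. We show that such mixtures force the energy to drop from one scale to the next, and we count them with a Jacobian. Second, stability is quadratic, so an energy error of order $\sqrt h$ gives only $h^{1/4}$ for the sets. We recover the lost square root by testing the scheme against solutions of a backward heat equation on the network.

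\subsection{Outline}
Section \ref{sec:setup} describes the scheme and the flow, states the results, and discusses related work on stability. Section \ref{sec:nonlocal} contains the estimates for non-local energies. The main results are proved in Section \ref{sec:proofs}. Three constructions that involve only the smooth flow are carried out in the Appendix.

\section{Problem Setup and Main Results}\label{sec:setup}

We work on a flat two-dimensional torus $\T$ and identify functions on $\T$ with periodic functions on $\R^2$. Integrals without a domain are over $\T$, and $\|\cdot\|$ is the $L^2$ norm. With $z$ a standard Gaussian vector in $\R^2$, we set $G_af(x)=\E f(x+az)$. We write $A\lesssim B$ for $A\le CB$. Constants $c,C>0$ may depend on the surface tensions and on the flow, but never on $h$.

\subsection{Discrete Set-Up}
There are $P\ge2$ phases. The surface tensions $\sigma_{ij}=\sigma(i,j)$ are admissible in the sense of \cite{FHLS}.

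\begin{assumption}\label{ass}
There are affinely independent $q_1,\dots,q_P\in\R^{P-1}$ with $\sigma_{ij}=|q_i-q_j|$.
\end{assumption}

This covers the original scheme, where $\sigma_{ij}=1$ for $i\neq j$. It implies the strict triangle inequality, and is equivalent to it if $P=3$. By Schoenberg's theorem \cite{Sch}, $\sum\sigma_{ij}c_ic_j<0$ whenever $c\ne0$ and $\sum c_i=0$. Equivalently, there are affinely independent $p_1,\dots,p_P\in\R^{P-1}$ with $\sigma_{ij}=|p_i-p_j|^2$.

A \emph{partition} is a measurable map $\chi:\T\to\{1,\dots,P\}$. We put $\chi_k=\one_{\{\chi=k\}}$ and $w=p_\chi$. The \emph{thresholding scheme} is
\begin{equation}\label{scheme}
\chi^{n+1}(x)\in\argmin_i\sum_j\sigma_{ij}\,(e^{h\Delta}\chi^n_j)(x),
\end{equation}
with ties broken in any measurable way. The \emph{non-local perimeter} at scale $a$ is
\[
E_a(\chi)=\frac{\sqrt\pi}{2a}\int\E\,\sigma\big(\chi(x),\chi(x+\sqrt2az)\big)\dd x=\frac{\sqrt\pi}{a}\int\big(|w|^2-|G_aw|^2\big).
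\]
Throughout,
\[
\e=\sqrt h,\qquad K=\sqrt\pi/\e,\qquad t_n=nh,\qquad U^n=G_\e w^n,\qquad W^n=G_\e U^n=e^{h\Delta}w^n.
\]
The sum in \eqref{scheme} is $|p_i|^2-2p_i\cdot W^n$ plus a term independent of $i$. Hence, as observed in \cite{EO}, $\chi^{n+1}$ minimizes
\begin{equation}\label{mm}
E_\e(\chi)+K\|G_\e w-U^n\|^2=K\int\big(|w|^2-2w\cdot W^n\big)+K\|U^n\|^2
\end{equation}
among all partitions. In particular $E_\e(\chi^n)$ is non-increasing.

\subsection{Continuum Framework}
A \emph{network} is a finite union of smooth embedded closed curves and arcs, which meet only at endpoints, and such that every endpoint is a junction of exactly three arcs. The components of its complement are labelled by phases, with different labels on the two sides of each curve. Let $\Omega_k$ be the region labelled $k$ and $I_{ij}=\partial\Omega_i\cap\partial\Omega_j$. Let $n_{ij}$ be the unit normal pointing from $\Omega_i$ to $\Omega_j$. With $s$ the arclength and $\tau$ the unit tangent, the curvature is defined by $\partial_s\tau=\kappa_{ij}n_{ij}$. At a junction of phases $i,j,k$, the arclength is measured away from the junction, and $\sum_{\rm cyc}$ runs over the pairs $ij,jk,ki$.

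\begin{definition}\label{def:flow}
A \textbf{regular flow} is a family of labelled networks $\Net(t)$, $0\le t\le T$, transported by a vector field $B\in C^\infty(\T\times[0,T];\R^2)$, such that
\[
B\cdot n_{ij}=\kappa_{ij}\ \text{ on }I_{ij}(t),\qquad \sum\nolimits_{\rm cyc}\sigma_{ij}n_{ij}=0\ \text{ at each junction.}
\]
We write $\bar\chi(t)$ for its partition and $\mathcal E(t)=\sum_{i<j}\sigma_{ij}\mathcal H^1(I_{ij}(t))$ for its energy.
\end{definition}

This is motion by curvature with Herring's angle condition; see \cite{BR,MNPS} for the existence theory. All angles at junctions lie in $(0,\pi)$, and $\sum_{\rm cyc}\sigma_{ij}\kappa_{ij}=0$ there. Let $D_t=\partial_t+B\cdot\nabla$ and
\[
d_k=\min\{\dist(\cdot,\Omega_k(t)),1\},\qquad d_{ij}=d_i+d_j.
\]
The $d_k$ are Lipschitz in $(x,t)$. Moreover $|D_td_k|\lesssim d_k$ and $\min\{\dist(\cdot,I_{ij}),1\}\lesssim d_{ij}$. We use the convention $(\nabla B)v=(v\cdot\nabla)B$. The following variant of the calibrations of \cite{FHLS} is constructed in the Appendix.

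\begin{lemma}\label{lem:cal}
There are smooth vector fields $\xi_k,v_k$ on $\T\times[0,T]$ with the following properties. For $i\neq j$, the field $\xi=\xi_{ij}:=(\xi_i-\xi_j)/\sigma_{ij}$ satisfies $|\xi|\le1$ everywhere and $\xi=n_{ij}$ on $I_{ij}$. With $Z=D_t\xi+(\nabla B)^{\mathsf T}\xi$,
\begin{gather}
B\cdot\xi+\dv\xi=O(d_{ij}),\qquad \xi\cdot D_t\xi=O(d_{ij}^2),\qquad Z-(Z\cdot\xi)\xi=O(d_{ij}),\label{cal}\\
v_i\cdot\nu\ge c-C(1-\nu\cdot\xi)\qquad\text{whenever }|\nu|\le1.\label{transv}
\end{gather}
\end{lemma}

\subsection{Main Results}

\begin{theorem}[Upper bound]\label{thm:upper}
Let Assumption \ref{ass} hold, let $\bar\chi$ be a regular flow on $[0,T]$, and run \eqref{scheme} from $\chi^0=\bar\chi(0)$. There is a constant $C$ such that, for all $h\in(0,1]$ and all $n$ with $t_n\le T$,
\[
\big|\{\chi^n\ne\bar\chi(t_n)\}\big|\le C\sqrt h,\qquad \big|E_{\sqrt h}(\chi^n)-\mathcal E(t_n)\big|\le C\sqrt h.
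\]
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
Let $P=3$ and $\sigma_{ij}=1$ for $i\ne j$. There are a flat torus, a regular flow $\bar\chi$ on $[0,1]$ and a constant $c>0$ such that, for all small $h$, the scheme started from $\bar\chi(0)$ satisfies
\[
\big|\{\chi^n\ne\bar\chi(t_n)\}\big|\ge c\sqrt h\qquad\text{whenever }\tfrac34\le t_n\le1.
\]
\end{theorem}

\begin{remark}
Nothing is assumed about the energy, regularity or topology of the computed partitions. The exact flow must be planar and smooth on the closed time interval, so topological changes are excluded. We make no claim about higher dimensions.
\end{remark}

\subsection{Discussion of Literature on Stability for Multiphase Flows}
The role played in \cite{GMT} by isoperimetric stability is played here by the relative energy method of Fischer, Hensel, Laux and Simon \cite{FHLS}. It is a dynamic version of the paired calibrations of \cite{LM}, and was extended to double bubbles in \cite{HL}. The algebra that leads to \eqref{algebra} below is taken from \cite{FHLS}.

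The method was adapted to diffuse interfaces in \cite{FLS}. Fischer and Marveggio \cite{FM} used it to obtain the rate $\e^{1/2}$ for a class of vectorial Allen--Cahn equations with interface width $\e$; for a recent convergence result towards Brakke flows see \cite{LT}. It is explained in \cite{FM} that the energy of a junction limits their argument to this rate, and the improvement to order $\e$ is left open there. The same obstruction is present for thresholding, with $\e=\sqrt h$, and Sections \ref{sec:dual} and \ref{sec:upper} overcome it.

We borrow several other ideas. The functions $\psi_k$ below are analogues of the approximate indicators in \cite{FM}. Inner variations of \eqref{mm} were used in \cite{LO}, and the monotonicity of $E_a$ across scales in \cite{EO}. Inequality \eqref{reverse} appears in \cite{BL}. Improving an energy estimate by duality is the Aubin--Nitsche argument from finite elements \cite{Nit}. The flow in Theorem \ref{thm:lower} is a standard numerical test \cite{GNS}.

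\section{Quantitative Estimates for Non-Local Energies}\label{sec:nonlocal}

In this section we fix a time $t$ and a partition $\chi$ with $E_\e(\chi)\le\mathcal E(0)$. All scales $a,b$ are at least $\e$, and constants are independent of $t,\chi,a,b$.

The function $g(v)=\int\sigma(\chi(x),\chi(x+v))\dd x$ is even and subadditive. Averaging $g(v)\le g(v+v')+g(v')$ over $|v'|\le\e$ gives $g(v)\lesssim\e$ for $|v|\le\e$. Therefore
\begin{equation}\label{sub}
\int|w(x+v)-w(x)|\dd x\lesssim g(v)\lesssim|v|+\e\qquad(v\in\R^2).
\end{equation}
In particular $E_a(\chi)\lesssim1$, $\|G_aw-w\|_{L^1}\lesssim a$ and $\|\nabla G_aw\|_{L^1}\lesssim1$.

\subsection{Mollified Partitions}
At scale $a$, put
\[
u_k=G_a\chi_k,\qquad U=G_aw,\qquad e=\frac{\sqrt\pi}a\sum_{k<l}\sigma_{kl}u_ku_l,\qquad e_k=\frac{u_k(1-u_k)}a.
\]
Then $\int e=E_a(\chi)$ and $e_k\lesssim e$. Let $\gamma$ and $\Phi$ be the standard normal density and distribution function, and let $\I=\gamma\circ\Phi^{-1}$. This function is concave and symmetric about $1/2$. For $s\le1/2$ it satisfies $s\lesssim\I(s)\lesssim s^{3/4}$ and $0\le s\I'(s)\le\I(s)$. We have $a\nabla u_k=\E[z\chi_k(x+az)]$, and half-planes have the largest first moment among sets of given Gaussian measure. Hence
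\begin{equation}\label{reverse}
a|\nabla u_k|\le\I(u_k).
\end{equation}

Let $\omega_a(x)=\frac1{4a^2}\exp(-(|x_1|+|x_2|)/a)$ and $\hat u_k=\omega_a*\chi_k$. At each point select, measurably, two phases $i,j$ with the largest values of $\hat u_k$, ordered so that $u_i\le u_j$. In pointwise formulas $i,j$ always denote this pair. Set
\[
\vartheta=\sum_{k\ne i,j}\hat u_k,\qquad u=u_i,\qquad \nu=-\frac{a\nabla u_i}{\I(u_i)},\qquad \xi=\xi_{ij},
\]
with $\nu=0$ if phase $i$ is null. Thus $\vartheta$ measures the presence of a third phase, and $|\nu|\le1$. Define
\[
e^\circ=\frac{\sqrt\pi}a\sigma_{ij}u(1-u),\qquad\rho=\frac{2\sqrt\pi}a\sigma_{ij}\I(u)^2,\qquad \x=e^\circ\big(1-\nu\cdot\xi+d_{ij}^2\big)+\frac\vartheta a,
\]
and
\[
\Theta_a=\frac1a\int\vartheta,\qquad X_a=\int\x,\qquad L=\sum_k\int\chi_k\dv\xi_k,\qquad \V=\sum_k\int\chi_kd_k.
\]
We call $X_a$ the \emph{excess}. Note that $\rho\lesssim e^\circ\lesssim\min\{e_i,e_j\}$, and that both $|\nu-\xi|^2$ and $1-|\xi|^2$ are at most $2(1-\nu\cdot\xi)$.

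For $k\ne i,j$ we have $u_k+a|\nabla u_k|\lesssim\vartheta$. Consequently
\begin{equation}\label{edge}
U=up_i+(1-u)p_j+O(\vartheta),\quad a\nabla U=-\I(u)(p_i-p_j)\otimes\nu+O(\vartheta),\quad e=e^\circ+O(\vartheta/a).
\end{equation}
Let $\Gamma$ be a function on $[0,1]$ with $|\Gamma'|+\I|\Gamma''|\lesssim1$, and let $u_S=\sum_{k\in S}u_k$ for a set $S$ of phases. Then
\begin{equation}\label{chain}
a\nabla\Gamma(u_S)=O(\vartheta)+\begin{cases}-\Gamma'(u)\I(u)\nu&\text{if }i\in S,\ j\notin S,\\ \Gamma'(1-u)\I(u)\nu&\text{if }j\in S,\ i\notin S,\\0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, in the first two cases $u_S$ is within $O(\vartheta)$ of $u$ or of $1-u$, and it lies in $[u,1-u]$, where $\I\ge\I(u)$. Formula \eqref{chain} applies to
\[
\Psi_1(s)=\sqrt\pi\int_0^s\frac{s'(1-s')}{\I(s')}\dd s',\qquad\Psi_2(s)=2\sqrt\pi\int_0^s\I(s')\dd s'.
\]
Both satisfy $\Psi(s)+\Psi(1-s)=1$, because $\int_\R\Phi(1-\Phi)=2\int_\R\gamma^2=1/\sqrt\pi$. Thus
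\begin{equation}\label{Psi1}
\nabla\Psi_1(u_k)=-(\delta_{ki}-\delta_{kj})\frac{e^\circ}{\sigma_{ij}}\nu+O(\vartheta/a),\qquad|\nabla\Psi_1(u_k)|\lesssim e_k.
\end{equation}
Combining this with \eqref{transv} gives, for every $k$,
\begin{equation}\label{mono}
c\,e_k\le-v_k\cdot\nabla\Psi_1(u_k)+C\big(e^\circ(1-\nu\cdot\xi)+\vartheta/a\big).
\end{equation}

\begin{lemma}\label{lem:one}
We have $L-E_a\lesssim\Theta_a+a$ and $X_a\lesssim(E_a-L)_++\V+\Theta_a+a$.
\end{lemma}

\begin{proof}
Multiply \eqref{Psi1} by $\xi_k$, sum over $k$, and integrate by parts. Since $\|\Psi_1(u_k)-\chi_k\|_{L^1}\lesssim a$, we get
\[
0\le\int e^\circ(1-\nu\cdot\xi)=E_a-L+O(\Theta_a+a).
\]
Multiplying \eqref{mono} by $d_k^2$ and integrating by parts gives $\int e_kd_k^2\lesssim\V+a+\Theta_a+\int e^\circ(1-\nu\cdot\xi)$.
\end{proof}

\subsection{Mixtures of Three Phases}
We now bound $\Theta_a$ in two different ways. The first bound is a quantitative form of subadditivity.

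\begin{lemma}\label{lem:drop}
We have $\Delta_a:=E_a-E_{2a}\ge0$ and $\Theta_a\lesssim\sum_{m\ge0}4^{-m}\Delta_{2^ma}$.
\end{lemma}

\begin{proof}
With $x_\pm=x\pm\sqrt2az$,
\[
\Delta_a=\frac{\sqrt\pi}{4a}\int\E\big[\sigma(\chi(x_-),\chi(x))+\sigma(\chi(x),\chi(x_+))-\sigma(\chi(x_-),\chi(x_+))\big]\dd x.
\]
The bracket is non-negative. By the strict triangle inequality it is at least $c$ when both $\chi(x_\pm)$ differ from $\chi(x)$. This event has probability at least $1/5$ on the set
\[
N_a=\bigcup_k\{\chi=k,\ G_{\sqrt2a}\chi_k\le2/5\}.
\]
Hence $|N_a|\lesssim a\Delta_a$.

Fix $x$. Let $a_m=2^ma$, let $\Ba_m\subset\R^2$ be the disc of radius $a_m/8$ about $x$, and let $\beta_m=a^{-2}|N_{a_m}\cap\Ba_m|$. Call phase $k$ \emph{visible at level $m$} if it has a point in $\Ba_m\setminus N_{a_m}$. In that case $G_{\sqrt2a_m}\chi_k(x)>1/3$, by \eqref{reverse}. So at most two phases are visible at each level. Also, a phase visible at level $m$ occupies an area at least $ca^2$ of $\Ba_{m+m_0}$, where $m_0$ is an absolute constant.

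Order the phases by the first level at which they are visible. Let $k$ not be among the first two, and let $m_1\le\infty$ be its first level. For $m<m_1$, all of phase $k$ in $\Ba_m$ lies in $N_{a_m}$. The decay of $\omega_a$ therefore gives
\[
\hat u_k(x)\lesssim\sum_{m<m_1}2^{-5m}\beta_m+2^{-5m_1}.
\]
If $m_1<\infty$, then three phases each occupy an area at least $ca^2$ of $\Ba_{m_1+m_0}$. One of them is not visible at level $m_1+m_0$, so $\beta_{m_1+m_0}\ge c$. In all cases $\vartheta(x)\lesssim\sum_m2^{-5m}\beta_m$. Finally, $\int\beta_m\dd x\lesssim4^m|N_{a_m}|\lesssim8^ma\Delta_{a_m}$.
\end{proof}

The second bound says that a partition with small excess has essentially no more junctions than the network. It is important that its constant does not depend on $a/b$.

\begin{lemma}\label{lem:count}
If $b\le a$, then $\Theta_a\lesssim a+X_b$.
\end{lemma}

\begin{proof}
We may assume $a\le1$. In this proof $\hat u_k$ and $\vartheta$ are taken at scale $a$, while $u_k,e_k,e^\circ,\nu,\x$ and the pair $i,j$ are taken at scale $b$. Put $\bar\x=\omega_a*\x+a$.

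\emph{Step 1: Reduction to the junctions.} The product exponential measure satisfies an $L^1$ Poincar\'e inequality. So for $0\le f\le1$ and $\hat f=\omega_a*f$,
\begin{equation}\label{poinc}
\hat f(1-\hat f)\lesssim\omega_a*\big(a|\nabla f|+f(1-f)\big).
\end{equation}
Apply this to $f=\Psi_1(u_k)$. Since $\omega_a\lesssim G_b\omega_a$ and $|\Psi_1(s)-s|\lesssim s(1-s)$, we obtain $\hat u_k(1-\hat u_k)\lesssim a\,\omega_a*e_k$. For any two phases $k_1,k_2$ we have $\vartheta\le\sum_{k\ne k_1,k_2}\hat u_k$, and also $\vartheta\le1-\hat u_k$ for every $k$. Hence
\begin{equation}\label{any2}
\vartheta\lesssim a\sum_{k\ne k_1,k_2}\omega_a*e_k.
\end{equation}
If $d_k\ge c$ on $\Ba(x,c)$, then $\omega_a*e_k(x)\lesssim\bar\x(x)$, because $e_kd_k^2\lesssim\x$ and the tail of $\omega_a$ contributes $O(a)$. Thus $\vartheta\lesssim a\bar\x$ at distance at least $r_0$ from the junctions, for any fixed $r_0>0$.

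\emph{Step 2: A Jacobian with a sign.} Let $o$ be a junction, say of phases $1,2,3$. By Herring's condition, the determinants $n_{12}\wedge n_{23}$, $n_{23}\wedge n_{31}$ and $n_{31}\wedge n_{12}$ at $o$ are non-zero and have one sign. Orient the plane so that they are positive, and fix $\eta>0$ so small that they stay above some $c>0$ when the vectors are moved by $2\eta$. Choose $r_0$ so that on $\Ba(o,4r_0)$ we have $|\xi_{kl}-n_{kl}(o)|\le\eta$ for $k,l\le3$, and $d_k\ge c$ for $k\ge4$. We work at points of $\Ba(o,2r_0)$.

For $kl\in\{12,23,31\}$ let
\[
\mu_{kl}=\omega_a*\big(\one_{\Ba(o,4r_0)}\one_{\{i,j\}=\{k,l\}}\,e^\circ/\sigma_{kl}\big).
\]
Let $\mu$ be the largest of these three numbers and $\mu'$ the second largest. By \eqref{any2},
\begin{equation}\label{second}
\vartheta\lesssim a(\mu'+\bar\x).
\end{equation}
Set $f_1=\Psi_1(u_1)$, $f_2=\Psi_1(u_2)$, $f_3=1-f_1-f_2\ge0$, and $g_k=\omega_a*f_k$. We use \eqref{Psi1} and $|\nu-\xi|\le\eta+(1-\nu\cdot\xi)/\eta$. They give vectors $n'_{kl}$ within $2\eta$ of $n_{kl}(o)$ such that
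\[
-\nabla g_1=\mu_{12}n_{12}'-\mu_{31}n_{31}'+O(\bar\x),\qquad-\nabla g_2=\mu_{23}n_{23}'-\mu_{12}n_{12}'+O(\bar\x).
\]
It follows that
\[
J:=\nabla g_1\wedge\nabla g_2\ge c\mu\mu'-C\bar\x(\mu+\bar\x),\qquad|\nabla g_k|\lesssim\mu+\bar\x,\qquad\mu\lesssim|\nabla g_1|+|\nabla g_2|+\bar\x.
\]
Let $\lambda=a^2+\min_k(1-g_k)$. Since $|\nabla\omega_a|\lesssim\omega_a/a$, we have $a|\nabla g_k|\lesssim\min\{g_k,1-g_k\}\le\lambda$. Since $f_3(1-f_3)\le f_1(1-f_1)+f_2(1-f_2)$, inequality \eqref{poinc} gives $\lambda\lesssim a(\mu+\bar\x)$. We claim that
\begin{equation}\label{jac}
c\mu'\le a\sum_{k=1}^3\frac{J}{a^2+1-g_k}+C\bar\x.
\end{equation}
The total weight multiplying $J$ is comparable to $a/\lambda$. If $\mu\ge C_1\bar\x$ with $C_1$ large, then $\lambda$ is comparable to $a\mu$, and \eqref{jac} follows from the lower bound for $J$. Otherwise both $\mu'$ and $a|J|/\lambda$ are $O(\bar\x)$. This proves the claim.

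\emph{Step 3: Integration.} With indices modulo $3$ we have $J=\nabla g_k\wedge\nabla g_{k+1}$. So, up to sign, the $k$th summand in \eqref{jac} is the curl of $g_{k+1}\nabla g_k/(a^2+1-g_k)$. This field is bounded by $|\nabla g_k|$, whose integral is $O(1)$. Integrating \eqref{jac} against a fixed cutoff gives $\int_{\Ba(o,r_0)}\mu'\lesssim a+X_b$. We conclude by \eqref{second} and Step 1.
\end{proof}

\begin{proposition}[Stability]\label{prop:stab}
There is a constant $\Lambda$ such that
\[
X_\e+\V\lesssim E_\e-L+\Lambda(\V+\e).
\]
\end{proposition}

\begin{proof}
Let $\e_m=2^m\e$ and $R=(E_\e-L)_++\V$. For an integer $N$ let $\theta=\min_{m<N}\Theta_{\e_m}$. Recall that $E_{\e_m}$ is non-increasing in $m$. For $k\ge N$, Lemmas \ref{lem:one} and \ref{lem:count} give
\[
E_\e-E_{\e_k}\lesssim R+\Theta_{\e_k}+\e_k\lesssim R+\min_{m<N}X_{\e_m}+\e_k\lesssim R+\theta+\e_k.
\]
By Lemma \ref{lem:drop} and telescoping,
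\[
N\theta\le\sum_{m<N}\Theta_{\e_m}\le C\sum_{l\ge0}4^{-l}\big(E_\e-E_{\e_{N+l}}\big)\le C'(R+\theta+2^N\e),
\]
where $C'$ is independent of $N$. Fix $N\ge2C'$. Then $\theta\lesssim R+\e$, and the same display gives $\Theta_\e\lesssim R+\e$. Lemma \ref{lem:one} now yields $X_\e\lesssim R+\e$. If $E_\e<L$, it also yields $L-E_\e\lesssim\V+\e$. So in all cases $R\le E_\e-L+C(\V+\e)$.
\end{proof}

\subsection{Approximate Indicators and the First Variation}
From now on $a=\e$. Let $\triangle$ be the simplex with vertices $p_k$. For $U\in\triangle$ let $m(U)$ be the distance to the nearest vertex. For $U=G_\e w$ we have $m(U)\lesssim\e e$, so $\int m(U)\lesssim\e$. We write $D$ for derivatives in $U$.

\begin{lemma}\label{lem:psi}
There are functions $\psi_k\ge0$ on $\triangle$ with $\sum_k\psi_k=1$, $\psi_k(p_l)=\delta_{kl}$, $|D\psi|\lesssim m^{3/4}$ and $|D^2\psi|\lesssim m^{-1/4}$. At each point $sp_i+(1-s)p_j$ of an edge they satisfy
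\[
\psi_i=\Psi_2(s),\qquad D\psi_k=(\delta_{ki}-\delta_{kj})\,2\sqrt\pi\,\I(s)\,\frac{p_i-p_j}{\sigma_{ij}}.
\]
\end{lemma}

\begin{proof}
Let $u_k$ be the barycentric coordinates of $U$, and let $s_{kl}=(U-p_l)\cdot(p_k-p_l)/\sigma_{kl}=1-s_{lk}$. By the strict triangle inequality, $s_{kl}\in(0,1)$ at every vertex other than $p_k,p_l$. So $s_{kl}$ is comparable to $1-u_l$ on $\triangle$. With $\mathbf b_k$ the standard basis of $\R^P$, define
\[
\psi=\sum_{k<l}\lambda_{kl}\psi^{kl},\qquad\psi^{kl}=\Psi_2(s_{kl})\mathbf b_k+\Psi_2(s_{lk})\mathbf b_l,\qquad\lambda_{kl}=\frac{(u_ku_l)^2}{\sum_{k'<l'}(u_{k'}u_{l'})^2}.
\]
This map is smooth away from the vertices. It agrees with $\psi^{kl}$ to first order along the edge from $p_k$ to $p_l$. Near a vertex $p_i$, write $\psi-\mathbf b_i=\sum\lambda_{kl}(\psi^{kl}-\mathbf b_i)$ and let $r\le2$. If $i\in\{k,l\}$, then $|D^r\lambda_{kl}|\lesssim m^{-r}$ and $|D^r(\psi^{kl}-\mathbf b_i)|\lesssim m^{7/4-r}$. Otherwise $|D^r\lambda_{kl}|\lesssim m^{2-r}$ and $\psi^{kl}$ is smooth near $p_i$.
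\end{proof}

In particular $D\psi$ is H\"older continuous with exponent $3/4$, and the first-order Taylor remainder from $U$ to $U'$ is at most $C\min\{|U'-U|^{7/4},|U'-U|^2m(U)^{-1/4}\}$. Suppose $|Q|\lesssim\e\,m(U)^{3/4}$. Distinguishing whether or not $|U'-U-Q|\le|Q|$, we get
\begin{equation}\label{taylor}
|\psi(U')-\psi(U)-D\psi(U)(U'-U)|\lesssim\e^2m(U)+|U'-U-Q|^{7/4}.
\end{equation}

Return to $U=G_\e w$ and abbreviate $\psi_k=\psi_k(U)$. On the segment from $U$ to $up_i+(1-u)p_j$ we have $m\gtrsim u$. So with $\vartheta'=\min\{\vartheta u^{-1/4},\vartheta^{3/4}\}$,
\begin{equation}\label{Dpsi}
D\psi_k(U)=(\delta_{ki}-\delta_{kj})\,2\sqrt\pi\,\I(u)\frac{p_i-p_j}{\sigma_{ij}}+O(\vartheta'),\qquad\I(u)\vartheta'+\vartheta'^2\lesssim\vartheta.
\end{equation}
Together with \eqref{edge} this gives
\begin{equation}\label{gradpsi}
\nabla\psi_k=-(\delta_{ki}-\delta_{kj})\frac\rho{\sigma_{ij}}\nu+O(\vartheta/\e),\qquad\psi_k=\Psi_2(u_k)+O(\vartheta).
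\end{equation}

For a smooth vector field $Y$ and $W=G_\e U$, define the first variation
\[
\mathcal A(\chi;Y)=K\int\Big((|w|^2-2w\cdot W)\dv Y-2w\cdot(Y\cdot\nabla)W\Big).
\]

\begin{lemma}\label{lem:var}
We have
\[
\mathcal A(\chi;Y)=\int\rho\,(\dv Y-\nu\cdot\nabla Y\nu)+O\big(X_\e\|Y\|_{C^1}+\e X_\e\|Y\|_{C^2}+\e^2\|Y\|_{C^3}\big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $k_h$ be the kernel of $e^{h\Delta}$ on $\R^2$. Symmetrizing in $x,x'$ gives
\[
\mathcal A=\frac K2\int_\T\int_{\R^2}|w(x)-w(x')|^2\Big(\dv Y(x)+\dv Y(x')-\frac{(Y(x)-Y(x'))\cdot(x-x')}{2\e^2}\Big)k_h(x-x')\dd x'\dd x.
\]
Let $\mu$ be the measure with density $\frac K2|w(x+\e y/\sqrt2)-w(x-\e y/\sqrt2)|^2$ with respect to $\mathrm dx$ and the standard Gaussian law of $y$. Its moments in $y$ are $O(1)$ by \eqref{sub}. Expanding about the midpoint,
\[
\mathcal A=\int(2\dv Y-y\cdot\nabla Yy)\dd\mu+O(\e^2\|Y\|_{C^3}).
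\]
Let $y,y'$ be independent standard Gaussians, and put $z=(y'+y)/\sqrt2$, $z'=(y'-y)/\sqrt2$. For a polynomial $\Pi(y,y')$,
\[
\frac K2\int f(x)\,\E\big[|w(x+\e z)-w(x+\e z')|^2\,\Pi\big]\dd x=\int\E_{y'}\big[f(x-\e y'/\sqrt2)\,\Pi\big]\dd\mu.
\]
For $\Pi=1$ the left side is $\int fe$. For $\Pi=y_\alpha y_\beta-y'_\alpha y'_\beta=-z_\alpha z'_\beta-z_\beta z'_\alpha$ it is $\int fS_{\alpha\beta}$, where
\begin{equation}\label{S}
S_{\alpha\beta}:=2K\e^2\,\partial_\alpha U\cdot\partial_\beta U=\rho\,\nu_\alpha\nu_\beta+O(\vartheta/\e).
\end{equation}
Both polynomials are even in $y'$. So the right sides are $\int f\dd\mu$ and $\int f(y_\alpha y_\beta-\delta_{\alpha\beta})\dd\mu$, up to $O(\e^2\|f\|_{C^2})$. Hence $\mathcal A=\int(e\dv Y-S:\nabla Y)+O(\e^2\|Y\|_{C^3})$.

\emph{Step 2.} It remains to estimate $\int f(e-\rho)$ for $f=\dv Y$. Let $H=\Psi_1-\Psi_2$, so that $H(1-s)=-H(s)$ and $|H(s)|\lesssim s(1-s)$. Up to $O(X_\e\|f\|_{C^0})$, the integral equals $\int f(e^\circ-\rho)\nu\cdot\xi$. By \eqref{chain}, and up to the same error, this equals $\sum_k\int\dv(f\xi_k)H(u_k)$.

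The function $\Gamma(s)=\int_0^sH/\I$ is symmetric about $1/2$ and satisfies the hypothesis of \eqref{chain}. Let $\Gamma_{kl}=\frac12(\Gamma(u_k)+\Gamma(u_l)-\Gamma(u_k+u_l))$. Then $\|\Gamma_{kl}\|_{L^1}\lesssim\e$ and
\[
\e\nabla\Gamma_{kl}=-\one_{\{k,l\}=\{i,j\}}H(u)\nu+O(\vartheta).
\]
With $c_{kl}=c_{lk}=\sigma_{kl}\dv(f\xi_{kl})\,\xi_{kl}$ we therefore have, up to errors $O(\e\x\|f\|_{C^1})$,
\[
\sum_k\dv(f\xi_k)H(u_k)\approx H(u)\,\nu\cdot c_{ij}\approx-\e\sum_{k<l}c_{kl}\cdot\nabla\Gamma_{kl}.
\]
The integral of the last sum is $O(\e^2\|f\|_{C^2})$, by integration by parts.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

We may assume that $h$ is small. By the triangle inequality along segments, the function $g$ associated with $\bar\chi(0)$ satisfies $g(v)\le\sum_{k<l}\sigma_{kl}\int_{I_{kl}}|v\cdot n_{kl}|$. Hence
\begin{equation}\label{init}
E_\e(\chi^n)\le E_\e(\chi^0)\le\mathcal E(0),
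\end{equation}
and Section \ref{sec:nonlocal} applies to every iterate.

\subsection{The Energy Estimate}
Let $X_n$ and $L_n$ be the values of $X_\e$ and $L$ for $\chi^n$ at time $t_n$. With $\Lambda$ from Proposition \ref{prop:stab}, put $\zeta_k=\dv\xi_k-\Lambda d_k$ and $\zeta_{ij}=(\zeta_i-\zeta_j)/\sigma_{ij}$. Define
\begin{gather*}
V_n=\sum_k\int d_k(t_n)\psi_k(U^n),\qquad F_n=E_\e(\chi^n)-\sum_k\int\zeta_k(t_n)\psi_k(U^n),\\
Q_n=-\frac1{2K}\sum_k\zeta_k(t_{n+1})D\psi_k(U^n),\qquad D_n=\frac Kh\|U^{n+1}-U^n-Q_n\|^2.
\end{gather*}
The field $Q_n$ is the increment predicted by the exact flow, so $D_n$ measures the error in the velocity.

\begin{proposition}\label{prop:energy}
We have $\max_n\big(X_n+V_n+|E_\e(\chi^n)-L_n|\big)+h\sum_nD_n\lesssim\e$.
\end{proposition}

\begin{proof}
Since $\|\psi_k(U^n)-\chi_k^n\|_{L^1}\lesssim\e$, Proposition \ref{prop:stab} gives a constant $C_0$ with
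\begin{equation}\label{coerc}
X_n+V_n+\e\lesssim F_n+C_0\e.
\end{equation}
The divergence theorem gives $L_0=\mathcal E(0)$, so $F_0\lesssim\e$ by \eqref{init}. We now estimate $F_{n+1}-F_n$. Write $\delta U=U^{n+1}-U^n$, and let all unmarked objects belong to $\chi^n$ and $t_n$.

First use $w\circ(\mathrm{id}+hB)^{-1}$ as a competitor in \eqref{mm}:
\[
E_\e(\chi^{n+1})-E_\e(\chi^n)+K\|\delta U\|^2\le K\int\Big[\big(|w|^2-2w\cdot W(x+hB)\big)\det(\mathrm{Id}+h\nabla B)-\big(|w|^2-2w\cdot W\big)\Big].
\]
We have $\|\nabla^rW\|_{L^1}\lesssim\e^{1-r}$ for $r\ge1$. So the right side is $h\mathcal A(\chi^n;B)-Kh^2\int w\cdot\nabla^2W[B,B]+O(\e^3)$. Moreover $\nabla G_\e(fw)=f\nabla U+O(1)$ for smooth $f$, and hence $-\int w\cdot\nabla^2W[B,B]=\|(B\cdot\nabla)U\|^2+O(1)$. By Lemma \ref{lem:var} and \eqref{S},
\begin{equation}\label{a}
E_\e(\chi^{n+1})-E_\e(\chi^n)+K\|\delta U\|^2\le h\int\rho\Big(\dv B-\nu\cdot\nabla B\nu+\tfrac12(B\cdot\nu)^2\Big)+Ch(X_n+\e).
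\end{equation}

Next apply \eqref{taylor} with $Q=Q_n$. By H\"older's and Young's inequalities, the integral of the remainder is at most a constant times
\begin{equation}\label{rem}
\e^3+(\e^3D_n)^{7/8}\lesssim h(\e+\e^{1/2}D_n).
\end{equation}
Completing the square and using \eqref{Dpsi} to compute $K\|Q_n\|^2$, we obtain for small $h$
\begin{equation}\label{b}
-K\|\delta U\|^2-\sum_k\int\zeta_k(t_{n+1})\big(\psi_k(U^{n+1})-\psi_k\big)\le-\frac h2D_n+\frac h2\int\rho\,\zeta_{ij}^2+Ch(X_n+\e).
\end{equation}

Finally, integrate $\partial_t\zeta_k$ over $[t_n,t_{n+1}]$, use $\partial_td_k\le-B\cdot\nabla d_k+Cd_k$, and integrate by parts in space. With \eqref{gradpsi} this gives
\begin{equation}\label{c}
-\sum_k\int\big(\zeta_k(t_{n+1})-\zeta_k(t_n)\big)\psi_k\le-h\int\rho\,\nu\cdot\Big(\partial_t\xi+\Lambda\frac{d_i-d_j}{\sigma_{ij}}B\Big)+Ch(X_n+V_n+\e).
\end{equation}

The field $(B\cdot\nabla)\xi_k+\xi_k\dv B-\nabla B\,\xi_k-B\dv\xi_k$ is divergence free. Testing it against $\nabla\psi_k$ and summing over $k$ shows that
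\[
\int\rho\dv B=\int\rho\,\nu\cdot\big(\nabla B\,\xi+B\dv\xi-(B\cdot\nabla)\xi\big)+O(X_n).
\]
After this substitution, the factors multiplying $h\rho$ in \eqref{a}, \eqref{b} and \eqref{c} add up to
\begin{equation}\label{algebra}
-(\nu-\xi)\cdot\nabla B(\nu-\xi)-(\nu-\xi)\cdot Z-\xi\cdot D_t\xi+\tfrac12(B\cdot\nu+\zeta_{ij})^2.
\end{equation}
By \eqref{cal} this is $O(1-\nu\cdot\xi+d_{ij}^2)$. Thus $F_{n+1}-F_n+\frac h2D_n\lesssim h(X_n+V_n+\e)$. The proposition follows from \eqref{coerc} and the discrete Gronwall inequality.
\end{proof}

The quantity $V_n$ is quadratic in the displacement of the interfaces, so Proposition \ref{prop:energy} gives only the rate $h^{1/4}$. Put
\[
M=\max\{\e^2,\max_nV_n\}.
\]
We know that $M\lesssim\e$, and our aim is $M\lesssim\e^2$.

We record two consequences of Proposition \ref{prop:energy}. They concern $\chi^n$ and the flow at any time $t$ with $|t-t_n|\le h$. For such $t$ we still have $X_\e\lesssim\e$ and $\sum_k\int d_k\psi_k\lesssim M$. First, for $\e\le r\lesssim1$,
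\begin{equation}\label{height}
\int e_k\min\{d_k,r\}^2\lesssim M+r^2\e.
\end{equation}
To see this, multiply \eqref{mono} by $\min\{d_k,r\}^2$, integrate by parts, and use $\Psi_1(u_k)\le\psi_k+C\e(e_k+\x)$. This bounds the left side by $C(M+r^2\e+\e\int e_k\min\{d_k,r\})$, and the last term is absorbed by Young's inequality.

Second, let $G_1,\dots,G_P$ be Lipschitz functions with $G_k=G_l$ on $I_{kl}$. Then
\begin{equation}\label{bulk}
\Big|\sum_k\int G_k(\psi_k-\bar\chi_k)\Big|\lesssim M\max_k\|G_k\|_{W^{1,\infty}}.
\end{equation}
Indeed, $\bar G=\sum_kG_k\bar\chi_k$ is Lipschitz, the sum equals $\sum_k\int(G_k-\bar G)\psi_k$, and $G_k-\bar G$ vanishes on $\Omega_k$.

\subsection{Duality}\label{sec:dual}
Fix $t_N\le T$ and $\delta\in[\sqrt\e,1]$, and put $r=r(t)=(t_N-t+\delta^2)^{1/2}$ for $0\le t\le t_N$. A function belongs to $\mathcal S^\alpha$ if
\[
|\partial_t^l\nabla^mf|\le C_{l,m}\,r^{-\alpha-m-2l}\qquad\text{for all }l,m\ge0,
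\]
with constants independent of $h,N,\delta$. For functions on the network we use $D_t$ and $\partial_s$ instead.

The dual problem is for functions $y_{kl}=-y_{lk}$ on $I_{kl}(t)$. With $\partial_t^\perp$ the time derivative along the normal motion, it reads
\begin{equation}\label{adjoint}
\partial_t^\perp y+\partial_s^2y=0;\qquad\text{at junctions, }\sum\nolimits_{\rm cyc}\sigma_{kl}y_{kl}=0\text{ and the three }\partial_sy_{kl}\text{ are equal.}
\end{equation}
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:adj}
Suppose $y(t_N)$ vanishes near the junctions and $\|y(t_N)\|_{H^m}\le C_m\delta^{-m}$ for all $m\ge0$. Then \eqref{adjoint} has a smooth solution on $[0,t_N]$. Moreover, there is a vector field $Y\in\mathcal S^{1/2}$ on $\T\times[0,t_N]$ such that $Y\cdot n_{kl}=y_{kl}$ on $I_{kl}$, $\|Y\|_{L^1(\Net(t))}\lesssim1$, and $\partial_s(Y\cdot\tau)=0$ at the endpoints of each arc.
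\end{lemma}

\begin{proposition}\label{prop:dual}
Let $\varphi$ be smooth and vanish near the junctions of $\Net(t_N)$. Suppose that $\|\varphi\|_{C^1}\lesssim\delta^{-3/2}$ and $\|\varphi\|_{H^m(\Net(t_N))}\le C_m\delta^{-m}$ for all $m\ge0$. Then for every phase $k_0$,
\[
\Big|\int\varphi\,\big(\psi_{k_0}(U^N)-\bar\chi_{k_0}(t_N)\big)\Big|\lesssim\e+M\delta^{-3/2}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:adj} with $y_{kl}(t_N)=(\delta_{kk_0}-\delta_{lk_0})\varphi/\sigma_{kl}$, and put $\varphi_k=Y\cdot\xi_k$. Let $\tilde\psi(t)$ interpolate the functions $\psi(U^n)$ linearly in time, and set
\[
\ell(t)=\sum_k\int\varphi_k\,(\tilde\psi_k-\bar\chi_k).
\]
By \eqref{bulk}, $\ell(t_N)$ differs from the integral in the statement by $O(M\delta^{-3/2})$. At time $0$,
\[
|\psi_k(U^0)-\bar\chi_k(0)|(x)\lesssim\e^{-1}\int_{\Net(0)}\exp(-|x-x'|/\e)\dd\mathcal H^1(x').
\]
Hence $|\ell(0)|\lesssim\e\|Y\|_{L^1(\Net(0))}+\e^2\delta^{-3/2}\lesssim\e$. Since $\int r^{-3/2}\dd t\lesssim1$ and $\int r^{-7/2}\dd t\lesssim\delta^{-3/2}$, by Proposition \ref{prop:energy} it suffices to prove
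\begin{equation}\label{goal}
|\ell'(t)|\lesssim\e r^{-3/2}+Mr^{-7/2}+D_n\qquad(t_n<t<t_{n+1}).
\end{equation}
Fix such a $t$. Unmarked objects now belong to $\chi^{n+1}$ and $t$. We write $\approx$ for equality up to the right side of \eqref{goal}, and we use $\e\le r^2\lesssim1$ without comment.

\emph{Step 1: The increment.} Let $\delta U=U^{n+1}-U^n$, $\delta\psi=\psi(U^{n+1})-\psi(U^n)$ and $Q=-\frac1{2K}\sum_k\zeta_kD\psi_k(U)$. We have $\|Q_n\|^2\lesssim\e^3$ and $|Q-Q_n|\lesssim\e|\delta U|^{3/4}+\e h$. Therefore
\begin{equation}\label{incr}
\|\delta U\|^2\lesssim\e^3(1+D_n),\qquad\|\delta U-Q\|^2\lesssim\e^3(\e+D_n).
\end{equation}
Expanding about $U=U^{n+1}$ as in \eqref{rem} gives $\|\delta\psi-D\psi(U)\delta U\|_{L^1}\lesssim h(\e+\e^{1/2}D_n)$. Since $\|D\psi(U)\|^2\lesssim\e$, we also have $\|\delta\psi\|_{L^1}\lesssim h(1+D_n)$. It follows that
\begin{equation}\label{ell}
\ell'\approx\sum_k\int\partial_t\varphi_k\,(\psi_k-\bar\chi_k)+\frac1h\sum_k\int\varphi_kD\psi_k(U)\cdot\delta U-\sum_{k<l}\sigma_{kl}\int_{I_{kl}}\kappa y.
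\end{equation}

\emph{Step 2: The Euler--Lagrange equation.} Insert $w\circ(\mathrm{id}+\lambda Y)^{-1}$ in \eqref{mm} and differentiate at $\lambda=0$. Since $W^n=W-G_\e\delta U$, the result is
\[
\mathcal A(\chi^{n+1};Y)=2K\int\delta U\cdot G_\e\big((Y\cdot\nabla)w\big).
\]
Moving the derivative onto the kernel and subtracting the constant $U(x)$ from $w$, we find
\[
\big|G_\e((Y\cdot\nabla)w)-(Y\cdot\nabla)U\big|(x)\lesssim\|Y\|_{C^1}\,\E\big[(1+|z|^2)\,|w(x+\e z)-U(x)|\big].
\]
The expectation is bounded, and its integral is $O(\e)$ by \eqref{sub}. So by \eqref{incr} this commutator contributes $O(\e r^{-3/2}(1+D_n)^{1/2})$, which is $\approx0$. Lemma \ref{lem:var} now gives
\begin{equation}\label{EL}
2K\int\delta U\cdot(Y\cdot\nabla)U\approx\int\rho\,(\dv Y-\nu\cdot\nabla Y\nu).
\end{equation}
By \eqref{edge} and \eqref{Dpsi},
\begin{align*}
J:=\sum_k\varphi_kD\psi_k(U)+2Kh\,(Y\cdot\nabla)U&=2\sqrt\pi\,\I(u)\,\big(Y\cdot(\xi-\nu)\big)(p_i-p_j)+O(|Y|\vartheta'),\\
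Q&=-\e\,\zeta_{ij}\,\I(u)(p_i-p_j)+O(\e\vartheta').
\end{align*}
In particular $\|J\|^2\lesssim r^{-1}\e X_\e\lesssim r^{-1}\e^2$, so $h^{-1}\int J\cdot(\delta U-Q)\approx0$ by \eqref{incr}. Since $\zeta_{ij}=-B\cdot\xi+O(d_{ij})$, we also have
\[
\frac1h\int J\cdot Q\approx-\int\rho\,(B\cdot\xi)\,Y\cdot(\nu-\xi).
\]
With \eqref{EL}, the middle term of \eqref{ell} is thus $\approx-\int\rho f_{ij}(x,\nu)$, where
\[
f_{kl}(x,\nu)=\dv Y-\nu\cdot\nabla Y\nu+(B\cdot\xi_{kl})\,Y\cdot(\nu-\xi_{kl}).
\]
We linearize $f_{kl}$ in $\nu$. Put
\begin{gather*}
\alpha_{kl}=\dv Y+\xi_{kl}\cdot\nabla Y\xi_{kl}-(B\cdot\xi_{kl})(Y\cdot\xi_{kl}),\\
\beta_{kl}=-\beta_{lk}=\sigma_{kl}\big(\alpha_{kl}\xi_{kl}-(\nabla Y+\nabla Y^{\mathsf T})\xi_{kl}+(B\cdot\xi_{kl})Y\big).
\end{gather*}
Then
\begin{equation}\label{lin}
f_{kl}(x,\nu)-\frac{\nu\cdot\beta_{kl}}{\sigma_{kl}}=\alpha_{kl}(1-\nu\cdot\xi_{kl})-(\nu-\xi_{kl})\cdot\nabla Y(\nu-\xi_{kl}).
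\end{equation}
On $I_{kl}$ this gives $\beta_{kl}\cdot n_{kl}=\sigma_{kl}(\partial_s(Y\cdot\tau)-\kappa y)$. When this is integrated over the network, the endpoint terms cancel by Herring's condition. Therefore
\begin{equation}\label{ell2}
\ell'\approx\sum_k\int\partial_t\varphi_k\,(\psi_k-\bar\chi_k)-\int\frac\rho{\sigma_{ij}}\,\nu\cdot\beta_{ij}+\sum_{k<l}\int_{I_{kl}}\beta_{kl}\cdot n_{kl}.
\end{equation}

\emph{Step 3: Use of the dual problem.} We claim that
\begin{equation}\label{crit}
\dv\beta_{kl}=\partial_t(\varphi_k-\varphi_l)\ \text{ on }I_{kl},\qquad\sum\nolimits_{\rm cyc}\beta_{kl}=0\ \text{ at junctions.}
\end{equation}
On $I_{kl}$ we have $\alpha_{kl}=2\dv Y-\partial_s(Y\cdot\tau)$. So the three $\alpha_{kl}$ agree at a junction, and the second claim follows from Herring's condition.

For the first claim, displace a curve of $I_{kl}$ by $\lambda\phi n$, with $\phi$ supported in its interior. By \eqref{lin}, the integrals of $\sigma_{kl}f_{kl}$ and of $\nu\cdot\beta_{kl}$ over the displaced curve differ by $O(\lambda^2)$. The derivative of the second at $\lambda=0$ is $\int\phi\dv\beta_{kl}$. For the first, recall that the normal, the curvature and the length element have variations $-\phi'\tau$, $\phi''+\kappa^2\phi$ and $-\kappa\phi$. Writing $y_\tau=Y\cdot\tau$, the part $\int(\dv Y-\nu\cdot\nabla Y\nu)=\mathrm{const}-\int\kappa\,Y\cdot\nu$ has derivative
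\[
-\int\phi\,\big(y''+\kappa\,n\cdot\partial_nY+(\kappa y_\tau)'\big).
\]
The part $\int(B\cdot\xi_{kl})\,Y\cdot(\nu-\xi_{kl})$ has derivative
\[
\int\phi\,\big(\kappa\,n\cdot\partial_nY+(\kappa y_\tau)'-\kappa\,\partial_n(Y\cdot\xi_{kl})\big).
\]
Hence $\dv\beta_{kl}=-\sigma_{kl}(y''+\kappa\,\partial_n(Y\cdot\xi_{kl}))$. By \eqref{adjoint} this equals $\sigma_{kl}\partial_t(Y\cdot\xi_{kl})$, as claimed.

\emph{Step 4: Cancellation of the linear terms.} We construct vector fields $\eta_k$ such that
\[
|\nabla^m\eta_k|\lesssim r^{-3/2-m}\quad(m=0,1,2),
\]
and such that $R_{kl}:=\beta_{kl}-(\eta_k-\eta_l)$ and $\dv R_{kl}$ vanish on $I_{kl}$. These properties are preserved by partitions of unity, so we may work locally. Away from the network take $\eta=0$. Near an interior point of $I_{kl}$ take $\eta_k=\beta_{kl}$ and all other fields zero.

Near a junction $o$, let $\beta=\sum_{\rm cyc}\beta_{kl}$. It suffices to write $\beta=\sum_{\rm cyc}R_{kl}$ with fields $R_{kl}$ that vanish as required and obey the same bounds. By \eqref{crit}, $\beta(o)=0$ and $\dv\beta(o)=0$. The three tangents at $o$ are pairwise non-parallel, so the matrices $\tau_{kl}\otimes n_{kl}$ span the trace-free matrices. Thus $\nabla\beta(o)=\sum_{\rm cyc}c_{kl}\,\tau_{kl}\otimes n_{kl}$ with $|c_{kl}|\lesssim r^{-5/2}$.

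Let $R'_{kl}$ be the product of $c_{kl}\tau_{kl}(o)$, the signed distance to the smoothly continued arc, and a cutoff at distance $cr$ from $o$. Then $R'_{kl}$ and its divergence vanish on the arc, and $\beta'=\beta-\sum_{\rm cyc}R_{kl}'$ vanishes at $o$ together with its gradient. Take a smooth angular partition of unity $\{\pi_{kl}\}$ about $o$ with $\pi_{kl}=0$ in a cone around $I_{kl}$. The fields $R_{kl}=R'_{kl}+\pi_{kl}\beta'$ have the required properties.

On $I_{kl}$ we have $n\cdot\partial_nR_{kl}=\dv R_{kl}=0$. So $R_{kl}\cdot\xi_{kl}$ vanishes there together with its gradient, and
\[
|\nu\cdot R_{ij}|\le|\nu-\xi||R_{ij}|+|\xi\cdot R_{ij}|\lesssim r^{-3/2}|\nu-\xi|^2+r^{-7/2}\min\{d_{ij},r\}^2.
\]
By \eqref{height} we may therefore replace $\beta_{kl}$ by $\eta_k-\eta_l$ in \eqref{ell2}. Then \eqref{gradpsi} and integration by parts give
\[
\ell'\approx\sum_k\int(\partial_t\varphi_k-\dv\eta_k)(\psi_k-\bar\chi_k).
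\]
By \eqref{crit}, estimate \eqref{bulk} applies, and it bounds this sum by $CMr^{-7/2}$. This proves \eqref{goal}.
\end{proof}

\subsection{Upper Bound}\label{sec:upper}
Proposition \ref{prop:dual} controls averages of the displacement at scale $\delta$. The excess controls its oscillation below that scale.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\delta\ge\sqrt\e$ be smaller than a constant depending on the flow. Fix $N$ and a phase $k$, work with $\chi^N$ at time $t_N$, and put $A=\{\psi_k>3/4\}$. By \eqref{gradpsi} and \eqref{transv},
\begin{equation}\label{pt}
|\nabla\psi_k|+\psi_k(1-\psi_k)/\e\lesssim e_k+\x,\qquad v_k\cdot\nabla\psi_k\le C\x.
\end{equation}
We split $\int\psi_kd_k$ into three parts. Let $\bar d=\min\{d_k,\delta\}$.

\emph{Step 1: The complement of $A$.} There $\psi_k\lesssim\e(e_k+\x)$. Since $d_k\le\bar d+\bar d^2/\delta^2$, estimate \eqref{height} gives
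\[
\int_{A^c}\psi_kd_k\lesssim\e\big((M+\delta^2\e)^{1/2}+M/\delta^2+\e\big).
\]

\emph{Step 2: The part of $A$ far from $\Omega_k$.} By \eqref{height} and \eqref{pt}, the function $\psi_k\bar d^2/\delta^2$ has $W^{1,1}$ norm $O(M/\delta^2+\e)$. The embedding $W^{1,1}\subset L^2$ gives
\[
|A\cap\{d_k\ge\delta\}|\lesssim(M/\delta^2+\e)^2.
\]

\emph{Step 3: The part of $A$ near $\Omega_k$.} Cover $\partial\Omega_k$ by pieces. A piece is either a closed curve, or the first two thirds of an arc starting from one of its junctions. Parametrize a piece lying in $I_{kl}$ by arclength $s$, with $s=0$ at the junction, and continue it smoothly to $s<0$. Give the coordinates $(s,z)$ to the point reached from it by following $v_k$ for a time $z$. By \eqref{transv}, $v_k$ points transversally out of $\Omega_k$.

The corners of $\Omega_k$ are convex. Hence there is a constant $C_1$ such that each point with $0<d_k<\delta$ has, for some piece, coordinates with $d_k/C_1\le z\le C_1\delta$ and $s\in\mathcal J$. Here $\mathcal J$ is the parameter range of the piece, enlarged by $[-C_1\delta,0]$ in the case of an arc.

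Consider the region where $|z|\le2C_1\delta$ and $s$ is within $O(\delta)$ of $\mathcal J$. There
\begin{equation}\label{tang}
-\partial_s\psi_k\lesssim(e_k\x)^{1/2}+\x.
\end{equation}
By \eqref{gradpsi}, it suffices to check that $\xi_{kl'}\cdot\partial_s\le Cd_{kl'}$ for each $l'\ne k$. For $l'=l$ the left side vanishes on the curve. For the third phase at the junction it is negative near the junction, because the corner is convex. In all remaining cases $d_{kl'}\ge c$.

Let $\hat\x(s)$ be the integral of $\x$ over the fibre $|z|\le2C_1\delta$. Then $\int\hat\x\dd s\lesssim\e$, and $\int e_k\dd z\lesssim1+\hat\x(s)$ by \eqref{mono}. Fix a smooth function $0\le\theta\le1$ that equals $1$ on $[-C_1,C_1]$ and is supported in $(-2C_1,2C_1)$. Define the height
\[
H(s)=\int\theta(z/\delta)\big(\psi_k(s,z)-\one_{z<0}\big)\dd z.
\]

Suppose that $\hat\x(s)\le c$ with $c$ small. By \eqref{pt}, the total increase of $\psi_k$ along the fibre is at most $1/4$. So if $(s,z_0)\in A$ with $0<z_0\le C_1\delta$, then $\psi_k\ge1/2$ for $z\le z_0$, and
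\[
H(s)\ge z_0-2\int\psi_k(1-\psi_k)\dd z\ge z_0-C\e.
\]
The remaining values of $s$ have measure $O(\e)$. Consequently
\begin{equation}\label{near}
\int_{\mathcal J}\int_0^{C_1\delta}z\,\one_A\dd z\dd s\lesssim\int_{\mathcal J}H_+^2\dd s+\e^2+\delta^2\e.
\end{equation}

By \eqref{tang}, $-H'\lesssim\hat\x^{1/2}+\hat\x$. Let $\bar H(s)$ be the average of $H$ against a smooth non-negative mollifier supported in $[s+C_2\delta,s+2C_2\delta]$. Since $\int\hat\x\lesssim\e\le\delta$,
\[
(H-\bar H)_+^2(s)\lesssim\delta\int_s^{s+2C_2\delta}\hat\x,\qquad\text{and so}\qquad\int_{\mathcal J}H_+^2\lesssim\int_{\mathcal J}\bar H^2+\delta^2\e.
\]
Choose $C_2$ so large that the fibres entering these averages meet no other curve. On them $\bar\chi_k=\one_{z<0}$. If $\|f\|_{L^2(\mathcal J)}=1$, then $\int_{\mathcal J}f\bar H=\int\varphi\,(\psi_k-\bar\chi_k)$, where $\varphi$ is a mollification of $f$ at scale $\delta$, multiplied by $\theta(z/\delta)$ and divided by the Jacobian of the coordinates. This $\varphi$ satisfies the hypotheses of Proposition \ref{prop:dual}. Hence $\|\bar H\|_{L^2(\mathcal J)}\lesssim\e+M\delta^{-3/2}$, and \eqref{near} is $O(\delta^2\e+M^2/\delta^3)$.

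\emph{Step 4: Conclusion.} Add the three parts, sum over $k$, and maximize over $N$. Using $\e\le\delta^2$, we obtain
\[
M\le C\big(\delta^2\e+\e\sqrt M+M^2/\delta^4\big).
\]
Take $\delta=C_3M^{1/4}$ with $C_3\ge1$ and $C_3^4\ge2C$. This choice is allowed for small $h$, because $\e^2\le M\lesssim\e$. It gives $M\lesssim\e\sqrt M$, that is, $M\lesssim\e^2$. Therefore
\[
\sum_k\int_{\T\setminus\Omega_k}\psi_k(U^N)\le\sum_k|\{0<d_k<\e\}|+M/\e\lesssim\e.
\]
Since $\|\psi_k(U^N)-\chi_k^N\|_{L^1}\lesssim\e$, the first estimate of the theorem follows. It implies $|L_N-\mathcal E(t_N)|\lesssim\e$, because $\mathcal E=\sum_k\int\bar\chi_k\dv\xi_k$. The second estimate then follows from Proposition \ref{prop:energy}.
\end{proof}

\subsection{Lower Bound}
We choose a flow for which symmetry restores the comparison principle, and we build a barrier that moves faster than the flow.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
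\emph{Step 1: The flow.} Let $\T=\R^2/(2\mathbb Z\times8\mathbb Z)$ and $c_0=\pi/3$. For $c$ near $c_0$ put
\[
f_c(x)=\int_0^x\tan\big(c(x'-\tfrac12)\big)\dd x',\qquad\text{so that}\qquad\frac{f_c''}{1+f_c'^2}=c.
\]
Let $\bar f$ be the $1$-periodic extension of $f_{c_0}|_{[0,1]}$, and set $\Omega_3(t)=\{|x_2|<1+\bar f(x_1)+c_0t\}$. The rest of the strip $S=\{0<x_1<1\}$ is $\Omega_1(t)$, and the rest of the other strip is $\Omega_2(t)$. All angles are $120^\circ$, and this is a regular flow on $[0,1]$.

\emph{Step 2: Comparison.} In this proof $u_k=e^{h\Delta}\chi_k$. Suppose that phase $1$ lies in $S$ and that phase $2$ is its mirror image under $x_1\mapsto-x_1$. The heat flow of $\chi_1-\chi_2$ vanishes on $\partial S$. So $u_1>u_2$ in $S$, unless phase $3$ fills the torus. By analyticity, $\{u_1=u_3\}$ is a null set. The scheme therefore preserves this structure, and in $S$ the new phase $3$ is the set where
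\[
u_3-u_1=e^{h\Delta}\big((1+\one_S)\chi_3\big)-e^{h\Delta}\one_S>0.
\]
This rule is monotone in $\chi_3$.

\emph{Step 3: The barrier.} Let $\lambda=\sqrt{2h}$. Fix a non-zero smooth function $0\le b\le1$ supported in $[1,2]$, and small constants $\eta,\mu>0$ to be chosen. Let $\phi$ be even and $1$-periodic, with
\[
\phi(x)=f_{c_0+2\mu\lambda}(x)+\eta\lambda^2\,b\Big(\frac{2x}{\sqrt3\lambda}\Big)\qquad(0\le x\le\tfrac12).
\]
Put
\[
A_n=\{|x_2|<1-\lambda^2+\phi(x_1)+(c_0+\mu\lambda)t_n\}.
\]
Then $A_0\subset\Omega_3(0)$, because $f_c$ decreases with $c$ on $[0,1]$. We claim that one step of the scheme maps $A_n$ to a set containing $A_{n+1}$. For $\chi_3=\one_{A_n}$, the function $u_3-u_1$ is non-increasing in $|x_2|\in[0,4]$. By symmetry it is thus enough to show that $R:=u_3-u_1>0$ at the points of the upper boundary of $A_{n+1}$ with $x_1=\lambda X\in[0,\frac12]$. Up to exponentially small terms,
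\[
R=\int_{|X'-X|\le1/(4\lambda)}\gamma(X'-X)\big[(1+\one_{X'>0})\Phi(\Xi)-\one_{X'>0}\big]\dd X',\quad\Xi=\frac{\phi(\lambda X')-\phi(\lambda X)}\lambda-\frac{(c_0+\mu\lambda)\lambda}2.
\]

Let $R_1$ be the same integral for a single smooth curve. That is, replace $\phi$ by $f=f_{c_0+2\mu\lambda}$ and the bracket by $2\Phi(\Xi)-1$. Expand in $\lambda$ about the point $x_1$, keeping $f$ and the speed fixed. The terms of orders $0$ and $2$ are odd in $X'-X$. Hence
\begin{equation}\label{R1}
R_1=\frac\lambda{\sqrt{2\pi(1+f'^2)}}\Big(\frac{f''}{1+f'^2}-c_0-\mu\lambda\Big)+O(\lambda^3)=\frac{\mu\lambda^2}{\sqrt{2\pi(1+f'^2)}}+O(\lambda^3).
\end{equation}

Now expand in $\lambda$ at fixed $X,X'$. With $s=2|X|/\sqrt3$,
\[
\frac{\phi(\lambda X)}\lambda=-\frac{|X|}{\sqrt3}+\lambda v(s)+O\big(\lambda^2(1+|X|^3)\big),\qquad v(s)=\frac{c_0}2s^2-\frac{2\mu}{\sqrt3}s+\eta b(s).
\]
The term of order $0$ in $R$ vanishes, by the mirror symmetry of the straight $120^\circ$ junction. The term of order $1$ is a positive constant times
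\[
\mathcal R(s)=\int_0^\infty k(s,s')\Big(v(s')-v(s)-\frac{c_0}2\Big)\dd s',\qquad k(s,s')=2\gamma(s'-s)+e^{-3s^2/8}\gamma(s'+s/2).
\]
The integrands of $R$ and $R_1$ agree when $X,X'>2$. So the Taylor remainder of $R-R_1$ is $O(\lambda^2e^{-s})$, uniformly for $\lambda X\le\frac12$. With \eqref{R1} we obtain
\begin{equation}\label{R}
R\ge c_1\lambda\mathcal R(s)+c_2\mu\lambda^2-C\lambda^2e^{-s}-C\lambda^3,\qquad c_1,c_2>0.
\end{equation}

Elementary Gaussian integrals give
\[
\int_0^\infty k(s,s')(s'-s)\dd s'=\mathcal K(s),\qquad\int_0^\infty k(s,s')(s'^2-s^2-1)\dd s'=\frac s2\,\mathcal K(s),
\]
where
\[
\mathcal K(s)=3\gamma(s)\Big(1-\frac s2\,\frac{\Phi(-s/2)}{\gamma(s/2)}\Big)>0.
\]
Thus
\[
\mathcal R(s)=\Big(\frac{c_0s}4-\frac{2\mu}{\sqrt3}\Big)\mathcal K(s)+\eta\int_0^\infty k(s,s')\big(b(s')-b(s)\big)\dd s'.
\]
The last integral is positive for $s\notin(1,2)$ and bounded on $[1,2]$. Choosing first $\eta$ and then $\mu$ small makes $\mathcal R>0$ on $[0,\infty)$. For large $s$, the second term of \eqref{R} dominates the errors. On any bounded range of $s$, the first term does. So $R>0$ for small $\lambda$, and the claim follows.

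\emph{Step 4: Conclusion.} By Steps 2 and 3, $\{\chi^n=3\}\supset A_n$ up to a null set. Also $f_{c_0+2\mu\lambda}\ge f_{c_0}-\mu\lambda/2$ on $[0,1]$ for small $\lambda$. For $t_n\ge3/4$, the set $A_n\setminus\Omega_3(t_n)$ therefore contains a layer of height $\mu\lambda/4-\lambda^2$ above the whole upper boundary of $\Omega_3(t_n)$.
\end{proof}

\appendix
\section{}

\begin{lemma}[Extension]\label{lem:ext}
Let $r$ be as in Section \ref{sec:dual}, or let $r\equiv1$. Let $f\in\mathcal S^\alpha$ be a function on the network that is continuous at the junctions and satisfies $\sum_{\rm cyc}\sigma_{kl}\partial_sf=0$ there. Then $f$ has an extension of class $\mathcal S^\alpha$ to $\T$.
\end{lemma}

\begin{proof}
Since $\sum_{\rm cyc}\sigma_{kl}\tau_{kl}=0$, the hypothesis says that the three derivatives at a junction are the values of a single linear form on the three tangents. Choose smooth time-dependent coordinates in which two of the arcs lie on the axes. After reparametrizing one coordinate, the third lies on the diagonal.

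Extend the data $f_1,f_2,f_3$ across the origin with Seeley's operator \cite{Seeley}, which is linear and bounded on every $C^m$. The function $g(s)=f_3(s)-f_1(s)-f_2(s)+f(0)$ satisfies $g(0)=g'(0)=0$. So
\[
f_1(x_1)+f_2(x_2)-f(0)+x_1x_2\int_0^1(1-\lambda)\,g''(\lambda x_1)\dd\lambda
\]
extends $f$, and it obeys the bounds of $\mathcal S^\alpha$ for $|x|\le cr$. Multiply it by a cutoff at scale $cr$ and subtract the result from $f$. The remaining data vanish within distance $c'r$ of the junctions. Extend them constantly along normals, with a cutoff at distance $c''r$.
\end{proof}

\begin{proof}[Calibration: Proof of Lemma \ref{lem:cal}]
Let $q_{kl}=(q_k-q_l)/\sigma_{kl}$, a unit vector. We construct a smooth family of linear maps $\mathsf A(x,t):\R^{P-1}\to\R^2$ of norm at most $1$, with $\mathsf Aq_{kl}=n_{kl}$ on $I_{kl}$. These constraints are convex, so by a partition of unity it is enough to work locally. Away from the network take $\mathsf A=0$. Near an interior point of $I_{kl}$ take $\mathsf A=n_{kl}\otimes q_{kl}$, with the normal extended as a unit field.

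At a junction $o(t)$, the unit vectors $q_{kl}$ satisfy the same cyclic linear relation as the vectors $n_{kl}(o)$. So the two triples have the same Gram matrix. Let $\mathsf A_0(t)$ be the orthogonal projection onto the span of the $q_{kl}$, followed by the isometry sending $q_{kl}$ to $n_{kl}(o)$. On each arc let $\theta$ be the angle from $n_{kl}(o)$ to $n_{kl}$. Then $\theta(o)=0$ and $\sum_{\rm cyc}\sigma_{kl}\partial_s\theta=\pm\sum_{\rm cyc}\sigma_{kl}\kappa_{kl}=0$. Extend $\theta$ near $o$ by Lemma \ref{lem:ext}, and let $\mathsf A$ be $\mathsf A_0$ followed by the rotation through $\theta$.

Set $\xi_k=\mathsf Aq_k$. By affine independence there are vectors $q_k^*$ with $q_k^*\cdot q_{kl}=1$ for all $l\ne k$. Set $v_k=\mathsf Aq_k^*$. For $|\nu|\le1$ we have $|\mathsf A^{\mathsf T}\nu-q_{ij}|^2\le2(1-\nu\cdot\xi_{ij})$, which gives \eqref{transv}.

The function $|\xi|^2$ attains its maximum on $I_{ij}$, so its gradient vanishes there. Hence $\dv\xi=-\kappa=-B\cdot\xi$ on $I_{ij}$. Because $B$ transports $I_{ij}$, both $D_t|\xi|^2$ and $D_t\nabla|\xi|^2$ vanish there, and therefore so does $\nabla D_t|\xi|^2$. Differentiating the relation $\xi\cdot\tau=0$ for a transported tangent vector gives $Z\cdot\tau=0$ on $I_{ij}$. Taylor's formula now yields \eqref{cal}.
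\end{proof}

\begin{proof}[The dual problem: Proof of Lemma \ref{lem:adj}]
Parametrize each curve smoothly over a fixed interval or circle, with unit speed near its endpoints. Reverse time, so that $\frac{\mathrm d}{\mathrm dt}r^2=1$. Then \eqref{adjoint} becomes $\dot y=\mathsf ay''+\mathsf by'$, with smooth coefficients, $\mathsf a\ge c$, and $\mathsf a=1$ near the endpoints. The boundary conditions no longer depend on time.

This is a variational parabolic problem in the $\sigma$-weighted $L^2$ space. Its form domain consists of the piecewise $H^1$ functions with $\sum_{\rm cyc}\sigma_{kl}y_{kl}=0$, and equality of the derivatives is the natural boundary condition. The form is smooth in time and satisfies G\aa rding's inequality. The data are compatible to all orders, since they vanish near the junctions. Such a problem has a solution that is smooth in time with values in the form domain \cite[\S\S26--27]{Wloka}. By the equation it is also smooth in space.

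The derivative $y_l=\partial_t^ly$ satisfies the same boundary conditions. It solves the same equation with a source whose norm is at most $C\Sigma_l$, where $\Sigma_l=\sum_{l'\le l}\|y_{l'}\|$. Testing with $y_l$ and with $y_{l+1}$ gives
\[
\frac{\mathrm d}{\mathrm dt}\|y_l\|^2+c\|y_l'\|^2\lesssim\Sigma_l^2,\qquad\frac{\mathrm d}{\mathrm dt}\|\sqrt{\mathsf a}\,y_l'\|^2+c\|y_{l+1}\|^2\lesssim\|y_l'\|^2+\Sigma_l^2.
\]
Multiply these by $r^{4l}$ and $r^{4l+2}$ respectively. Induction on $l$ yields
\[
\sup_tr^{4l}\|y_l\|^2+\int\big(r^{4l}\|y_l'\|^2+r^{4l+2}\|y_{l+1}\|^2\big)\dd t\lesssim1.
\]
The equation then gives $\|y\|_{H^{2l}}\lesssim r^{-2l}$. By one-dimensional interpolation and the equation again, $y\in\mathcal S^{1/2}$.

At each junction $o$, the first boundary condition provides a unique vector $Y_0(t)$ with $Y_0\cdot n_{kl}=y_{kl}$ for the three arcs. On the network set $Y=yn+y_\tau\tau$. Here $y_\tau$ is the constant $Y_0\cdot\tau(o)$ times a cutoff at distance $cr$ from $o$, and it vanishes away from the junctions. This field is continuous, lies in $\mathcal S^{1/2}$, and has bounded $L^1$ norm. At a junction $\partial_sy_\tau=0$, so
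\[
\partial_sY=(\partial_sy)\,n+\kappa\,(y_\tau n-y\tau).
\]
The number $\partial_sy$ is the same for the three arcs. So is the vector $y_\tau n-y\tau$, which is $Y_0$ rotated by a right angle. Hence $\sum_{\rm cyc}\sigma_{kl}\partial_sY=0$, and Lemma \ref{lem:ext} extends each component of $Y$ to $\T$.
\end{proof}

\end{document}
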